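\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\div{{\rm div}\,}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\eps{\varepsilon}

\begin{document}

\title{Well posedness and absence of shocks for a class of\\ quasilinear systems with transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study first order quasilinear systems made of two blocks, the flux of each depending only on the other, as in nonlinear elasticity, Lagrangian gas dynamics and nonlinear optics. One block is perturbed by a space-independent transport noise of arbitrarily small intensity, which preserves the energy. In every dimension, shocks almost surely do not form: a smooth solution persists as long as it stays in a compact set of states. For fluxes with bounded derivatives, such as that of the 3D Maxwell equations in a Kerr medium, the system is globally well posed for large data, even without hyperbolicity. For one-dimensional elasticity we obtain global smooth solutions also for stresses of polynomial or exponential growth.
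\end{abstract}

\tableofcontents

\section{Introduction}

The object of this paper is the stochastic system of conservation laws
\begin{equation}\label{system}
\left\{\begin{aligned}
\d U&=\div a(V)\,\d t,\\
\d V&=\div b(U)\,\d t+\sqrt{2\nu}\,\nabla V\circ\d B
\end{aligned}\right.
\end{equation}
on the torus $\T^d=\R^d/\Z^d$, $d\ge1$. The unknowns take values in open sets $\cU\subset\R^{m_1}$ and $\cV\subset\R^{m_2}$, and the fluxes $a:\cV\to\R^{m_1\times d}$, $b:\cU\to\R^{m_2\times d}$ are smooth. The noise is $\nabla V\circ\d B=\sum_j\partial_jV\circ\d B^j$, where $B$ is a standard Brownian motion in $\R^d$ and $\circ$ denotes Stratonovich integration. We shall prove that, however small $\nu>0$ is, this noise suppresses the formation of shocks with probability one.

Our first example is nonlinear elasticity, with deformation gradient $F$, velocity $v$, stored energy $\Psi$ and stress $\sigma=D\Psi$:
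\begin{equation}\label{elasticity}
\partial_tF=\nabla v,\qquad \d v=\div\sigma(F)\,\d t+\sqrt{2\nu}\,\nabla v\circ\d B.
\end{equation}
If $d=1$, $F>0$ and $-\sigma$ is the pressure, this is isentropic gas dynamics in Lagrangian coordinates. The second example is the Maxwell system in a Kerr medium on $\T^3$:
\begin{equation}\label{kerr}
\partial_tD={\rm curl}\,H,\qquad \d H=-{\rm curl}\,E\,\d t+\sqrt{2\nu}\,\nabla H\circ\d B,\qquad D=(1+|E|^2)E.
\end{equation}
The noise only translates $V$, so it does not change any integral $\int h(V)\,\d x$. Hence the energy is conserved pathwise in both examples; for \eqref{elasticity} it is $\int(\frac12|v|^2+\Psi(F))\,\d x$. We now recall what is known about such systems, without and with noise.

For $\nu=0$, smooth solutions of genuinely nonlinear hyperbolic systems break down in finite time, as shown by Lax \cite{Lax} and John \cite{John}: the solution remains bounded while its gradient blows up. This happens for periodic data of arbitrarily small amplitude. It happens for \eqref{elasticity} with $d=1$ near any state where $\sigma'>0$ and $\sigma''\ne0$, and for plane waves of \eqref{kerr}. In several dimensions there is no global well posedness theory for large data, see \cite{Daf}. If hyperbolicity fails, as for double-well energies, the Cauchy problem is ill posed even locally \cite{Met}.

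Flandoli, Gubinelli and Priola \cite{FGP} discovered that the noise in \eqref{system} regularizes linear transport equations. Whether transport noise can also prevent the singularities of nonlinear inviscid equations is a central question of \cite{Fla}, and for shocks the known answers are negative. A space-independent noise has no effect on the Burgers equation \cite{FGP,Fla}, and shocks also form under smooth space-dependent noise \cite{ABT}. The regularizing effects of nonlinear noise found in \cite{GS,GG} concern entropy or viscosity solutions, and do not exclude shocks. Starting from the scaling limit of Galeati \cite{Gal}, transport noise has been shown to suppress blow-up in many \emph{dissipative} equations \cite{FL,FGL}, most recently in the 3D Navier--Stokes equations \cite{Agr}. Those results require a strong noise adapted to the size of the data, and they hold with high probability. Probability one can be reached by a superlinear noise that does not conserve energy \cite{BMX}.

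Transport noise acting on the velocity of a wave equation has appeared before. It was used by Liu and Luo \cite{LL} in scaling limits for semilinear waves, and by Breit and Mensah \cite{BM} to prevent self-intersection of an elastic structure. It is a continuum analogue of the momentum exchange noise of \cite{BBO}. We know of no published result in which a linear energy-preserving noise prevents shocks in a genuinely nonlinear system.

\begin{remark}
It is essential that the two blocks move relative to each other. If the same noise is added to both equations in \eqref{system}, then $(U,V)(t,x-\sqrt{2\nu}B_t)$ solves the deterministic system, and shocks form at the same time as before. This is the obstruction met for the Burgers equation.
\end{remark}

The It\^o form of the second equation in \eqref{system} is
\begin{equation}\label{ito}
\d V=\big(\div b(U)+\nu\Delta V\big)\,\d t+\sqrt{2\nu}\,\nabla V\cdot\d B.
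\end{equation}
Without the martingale, \eqref{elasticity} would be the system of viscoelasticity, whose global theory is classical \cite{And,Pego,Ryb}. However, the martingale returns all the energy that $\nu\Delta V$ removes, and there is no parabolic smoothing: if $b=0$, then $V$ is a translate of $V_0$. We use instead the It\^o--Tanaka trick \cite{FGP}, according to which averaging along a Brownian path gains derivatives; see \cite{CG,DR} for pathwise and random versions. The point is that it can be applied to both equations at once. Each flux is differentiable in time in the frame of its own block, and is seen by the other block only along a Brownian path. The derivative gained in this way is exactly the one lost in the divergence.

We fix some notation. Throughout, $q<\infty$ satisfies $q>d$ and $q\ge2$, so that $W^{1,q}=W^{1,q}(\T^d)$ embeds into $C(\T^d)$. We write $\<\cdot,\cdot\>$ for the scalar product in $L^2$, and $\bar f$ for the mean of $f$ over the torus. The letter $C$ denotes a constant which may change from line to line. The filtration satisfies the usual conditions, and initial data are deterministic.

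\begin{definition}
Let $\tau$ be a bounded stopping time. A solution of \eqref{system} on $[0,\tau]$ is an adapted process $(U,V)$ with paths in $C([0,\tau],W^{1,q})$ and values in $\cU\times\cV$, such that the first equation of \eqref{system} and \eqref{ito}, integrated in time, hold in the sense of distributions. A global solution is a solution on $[0,T]$ for every $T>0$.
\end{definition}

\subsection{Global well posedness for Lipschitz fluxes}

Our first result holds in every dimension and for data of any size.

\begin{theorem}\label{thm-lip}
Let $\nu>0$, $\cU=\R^{m_1}$, $\cV=\R^{m_2}$, and assume that $Da$ and $Db$ are bounded. For every $(U_0,V_0)\in W^{1,q}$, system \eqref{system} has a global solution, which is pathwise unique. For all $T>0$ and $r\ge2$,
\begin{equation}\label{moment}
\E\sup_{t\le T}\|(U_t,V_t)\|_{W^{1,q}}^r\le C\big(1+\|(U_0,V_0)\|_{W^{1,q}}\big)^r,
\end{equation}
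with $C$ independent of the data. The solution depends continuously on the data, in probability in $C([0,T],W^{1,q})$. If the data are smooth, then almost surely $(U,V)\in C([0,\infty),C^\infty(\T^d))$.
\end{theorem}

The Jacobian of $E\mapsto(1+|E|^2)E$ is symmetric and bounded below by the identity, so the inverse map is smooth with bounded derivative. Thus Theorem \ref{thm-lip} applies to \eqref{kerr} with its constitutive law unchanged. It also applies to \eqref{elasticity} whenever $D^2\Psi$ is bounded. No convexity or hyperbolicity is assumed.

\subsection{Absence of shocks for general fluxes}

For arbitrary smooth fluxes, the gradient cannot blow up while the solution stays in a compact set of states.

\begin{theorem}\label{thm-general}
Let $\nu>0$, and let $(U_0,V_0)\in W^{1,q}$ take values in $\cU\times\cV$. There exist a stopping time $\tau^*>0$ and a process $(U,V)$ on $[0,\tau^*)$, which solves \eqref{system} up to every bounded stopping time $\tau<\tau^*$, with the following properties.
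\begin{itemize}
\item[\rm(i)] Any solution on an interval $[0,\tau]$ with the same data satisfies $\tau<\tau^*$ and coincides with $(U,V)$.
\item[\rm(ii)] Almost surely on $\{\tau^*<\infty\}$, the values of $(U,V)$ on $[0,\tau^*)\times\T^d$ are not contained in any compact subset of $\cU\times\cV$.
\item[\rm(iii)] If the data are smooth, then $(U,V)\in C([0,\tau^*),C^\infty(\T^d))$ almost surely.
\end{itemize}
\end{theorem}

For $\nu=0$, the analogue of (ii) is false by \cite{Lax,John}.

\subsection{Global regularity for one-dimensional elasticity}

In one dimension, energy conservation allows us to exclude the remaining alternative for a large class of non-Lipschitz stresses. Let $\Psi\in C^\infty(\R)$ and $\sigma=\Psi'$ satisfy, for some $C_0>0$,
\begin{equation}\label{hyp}
\Psi\ge0,\qquad \sigma'\ge-C_0,\qquad |\sigma|\le C_0(1+\Psi),\qquad |\sigma'(F)|\le C_0e^{C_0|F|}.
\end{equation}
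Every nonnegative polynomial $\Psi$ is admissible. This includes the Fermi--Pasta--Ulam energy $\frac12F^2+\frac14F^4$ and the double well $(F^2-1)^2$. The Toda energy $e^{-F}+F-1$ is admissible as well.

\begin{theorem}\label{thm-1d}
Let $d=1$, $\nu>0$, and assume \eqref{hyp}. For all $F_0,v_0\in C^\infty(\T)$, system \eqref{elasticity} has a unique global solution, and almost surely $(F,v)\in C([0,\infty),C^\infty(\T))$.
\end{theorem}

\begin{remark}
For gas dynamics with pressure $F^{-\gamma}$, and for multi-dimensional elasticity with unbounded $D^2\Psi$, we obtain only Theorem \ref{thm-general}. It excludes shocks, but not, for instance, the appearance of vacuum. In all our results the exceptional null set may depend on the data, and the constants degenerate as $\nu\to0$.
\end{remark}

The paper is organized as follows. Section \ref{sec-prelim} contains some standard inequalities and the averaging estimate. Theorems \ref{thm-lip} and \ref{thm-general} are proved in Section \ref{sec-wp}, and Theorem \ref{thm-1d} in Section \ref{sec-1d}.

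\section{Preliminaries}\label{sec-prelim}

Taking $\nu t$ as the new time variable divides the fluxes by $\nu$ and makes the intensity equal to $1$. We therefore assume from now on that $\nu=1$, and we set $\beta=\sqrt2\,B$, a Brownian motion with generator $\Delta$.

\subsection{Some basic estimates}

Let $s\ge1$ be an integer and $\Phi$ a smooth map defined on the whole space. The Gagliardo--Nirenberg inequalities give the usual Moser estimates (cf.\ \cite[Chapter 13]{Tay}):
\begin{align}
\|\partial^\alpha f\,\partial^\gamma g\|_{L^q}&\le C\big(\|f\|_{L^\infty}\|g\|_{W^{s,q}}+\|f\|_{W^{s,q}}\|g\|_{L^\infty}\big),&&|\alpha|+|\gamma|\le s,\label{product}\\
\|\Phi(f)\|_{W^{s,q}}&\le C_R\big(1+\|f\|_{W^{s,q}}\big),&&\|f\|_{L^\infty}\le R.\label{compose}
\end{align}
By the chain rule and the embedding $W^{1,q}\subset L^\infty$, we also have
\begin{equation}\label{lipschitz}
\|\Phi(f)-\Phi(g)\|_{W^{1,q}}\le C_R\|f-g\|_{W^{1,q}}\quad\text{if }\|f\|_{W^{1,q}},\|g\|_{W^{1,q}}\le R.
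\end{equation}

For $\lambda\ge1$ let $K_\lambda=(\lambda-\Delta)^{-1}=\int_0^\infty e^{-\lambda t}e^{t\Delta}\,\d t$. The bound $\|\nabla e^{t\Delta}f\|_{L^q}\le Ct^{-1/2}\|f\|_{L^q}$ and the Calder\'on--Zygmund inequality yield
\begin{equation}\label{resolvent}
\|K_\lambda\div h\|_{W^{s,q}}\le C\lambda^{-1/2}\|h\|_{W^{s,q}},\qquad
\|K_\lambda\div h\|_{W^{s,q}}\le C_\lambda\|h\|_{W^{s-1,q}},
\end{equation}
where $C$ does not depend on $\lambda$.

We need two martingale inequalities. The first is the Burkholder--Davis--Gundy (BDG) inequality in $L^q$, $q\ge2$, see \cite{NVW}: for $r\ge2$ and stopping times $\tau\le T$,
\begin{equation}\label{bdg}
\E\sup_{t\le\tau}\Big\|\int_0^tf\cdot\d\beta\Big\|_{W^{s,q}}^r\le C\,\E\Big(\int_0^\tau\|f\|_{W^{s,q}}^2\,\d t\Big)^{r/2}\le C_T\,\E\int_0^\tau\|f\|_{W^{s,q}}^r\,\d t.
\end{equation}
The second concerns a real continuous local martingale $M$ with $M_0=0$: for every $c>0$,
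\begin{equation}\label{expmart}
\E\exp\Big(c\sup_{t\le\tau}|M_t|\Big)\le3\big(\E\exp(4c^2[M]_\tau)\big)^{1/2}.
\end{equation}
Indeed, $e^{cM}=Z^{1/4}e^{2c^2[M]}$, where $Z=e^{4cM-8c^2[M]}$ is a positive supermartingale. Since $\P(\sup Z>z)\le1/z$, we have $\E\sup Z^{1/2}\le2$. It remains to apply the Cauchy--Schwarz inequality, and to repeat the argument for $-M$.

\subsection{An averaging estimate}

Define the random translations $\Gamma_tf(x)=f(x+\beta_t)$. They are isometries of all Sobolev spaces, and commute with derivatives, convolutions and composition with the fluxes. Put $Y_t=\Gamma_t^{-1}V_t$. Applying It\^o's formula to each Fourier coefficient, one sees that \eqref{system} is equivalent to the random system
\begin{equation}\label{frame}
\partial_tU=\Gamma_t\,\div a(Y),\qquad \partial_tY=\Gamma_t^{-1}\div b(U).
\end{equation}
In particular, the paths of $U$ and $Y$ are of class $C^1$ with values in $L^q$. The next lemma shows that the time integrals of the right-hand sides do not lose a derivative.

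\begin{lemma}\label{lem-average}
Let $s\ge1$, $r\ge2$, and let $\tau\le T$ be a stopping time. Let $h$ be an adapted process on $[0,\tau]$ whose paths are continuous in $W^{s,q}$ and of class $C^1$ in $W^{s-1,q}$. Set $A_t=\int_0^t\Gamma_{t'}^{\pm1}\div h_{t'}\,\d t'$. Then $A$ is continuous in $W^{s,q}$, and for every $\lambda\ge1$,
$$
\E\sup_{t\le\tau}\|A_t\|_{W^{s,q}}^r\le C\lambda^{-r/2}\,\E\sup_{t\le\tau}\|h_t\|_{W^{s,q}}^r+C_{\lambda,T}\,\E\int_0^\tau\big(\|h\|_{W^{s,q}}^r+\|\partial_th\|_{W^{s-1,q}}^r\big)\,\d t,
$$
where $C$ is independent of $\lambda$.
\end{lemma}

\begin{proof}
Let $g=K_\lambda\div h$, so that $\Delta g=\lambda g-\div h$. Since $g$ is adapted and of class $C^1$ in time, It\^o's formula for its Fourier coefficients gives
$$\d(\Gamma^{\pm1}g)=\Gamma^{\pm1}(\partial_tg+\Delta g)\,\d t\pm\Gamma^{\pm1}\nabla g\cdot\d\beta.$$
Therefore
$$A_t=g_0-\Gamma_t^{\pm1}g_t+\int_0^t\Gamma^{\pm1}(\lambda g+\partial_tg)\,\d t'\pm\int_0^t\Gamma^{\pm1}\nabla g\cdot\d\beta.$$
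By \eqref{resolvent}, we have
$$\|g\|_{W^{s,q}}\le C\lambda^{-1/2}\|h\|_{W^{s,q}},\quad\|\nabla g\|_{W^{s,q}}\le C_\lambda\|h\|_{W^{s,q}},\quad\|\partial_tg\|_{W^{s,q}}\le C_\lambda\|\partial_th\|_{W^{s-1,q}}.$$
Thus all terms are continuous in $W^{s,q}$, and the estimate follows from H\"older's inequality and \eqref{bdg}.
\end{proof}

\begin{corollary}\label{cor-gronwall}
Let $h^1,h^2$ be as in Lemma \ref{lem-average}, and let $X^1,X^2$ solve
$$\partial_tX^1=\Gamma_t\,\div h^1,\qquad\partial_tX^2=\Gamma_t^{-1}\div h^2$$
with deterministic data in $W^{s,q}$. Write $N_t=\|X^1_t\|_{W^{s,q}}+\|X^2_t\|_{W^{s,q}}$. Assume that, for some constants $L,\delta\ge0$,
\begin{equation}\label{closure}
\|h^i_t\|_{W^{s,q}}+\|\partial_th^i_t\|_{W^{s-1,q}}\le L(N_t+\delta),\qquad t\le\tau,\ i=1,2.
\end{equation}
Then $\E\sup_{t\le\tau}N_t^r\le C(N_0+\delta)^r$, where $C$ depends only on $L,T,r,s,q$ and the dimensions.
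\end{corollary}

\begin{proof}
By stopping when $N$ reaches a large level and using Fatou's lemma, we may assume that $N$ is bounded. Let $f(t)=\E\sup_{t'\le t\wedge\tau}N_{t'}^r$. Lemma \ref{lem-average}, applied with the stopping time $t\wedge\tau$, gives
$$f(t)\le CN_0^r+CL^r\lambda^{-r/2}\big(f(t)+\delta^r\big)+C_{\lambda,T}L^r\int_0^t\big(f(t')+\delta^r\big)\,\d t'.$$
We choose $\lambda$ such that $CL^r\lambda^{-r/2}\le1/2$ and apply Gronwall's inequality.
\end{proof}

\section{Well posedness of \eqref{system}}\label{sec-wp}

In Section \ref{subsec-apriori} we derive a priori and stability estimates, assuming that $Da$ and $Db$ are bounded. The solutions are constructed in Section \ref{subsec-construction}.

\subsection{A priori estimates}\label{subsec-apriori}

For $\eps\in(0,1]$, let $J_\eps$ be the convolution with a smooth probability density supported in the ball of radius $\eps$, and let $J_0$ be the identity. These operators are contractions on all $W^{s,q}$, and $\|(J_\eps-J_0)f\|_{W^{s,q}}\le C\eps\|f\|_{W^{s+1,q}}$. Consider
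\begin{equation}\label{approx}
\partial_tU=\Gamma_t\,\div J_\eps a(Y),\qquad \partial_tY=\Gamma_t^{-1}\div J_\eps b(U).
\end{equation}
For $\eps=0$ this is \eqref{frame}. For $\eps>0$ we only take smooth data. In that case \eqref{approx} is, for each path of $\beta$, an ordinary differential equation in $C(\T^d)$ with a globally Lipschitz right-hand side. Picard iteration gives a global adapted solution, which is smooth in $x$.

\begin{proposition}\label{prop-apriori}
\begin{itemize}
\item[\rm(i)] Every solution of \eqref{approx} on $[0,T]$ satisfies the bound \eqref{moment}, uniformly in $\eps\in[0,1]$.
\item[\rm(ii)] For fixed smooth data and every $s\ge1$, the random variables $\sup_{t\le T}\|(U_t,Y_t)\|_{W^{s,q}}$ are bounded in probability, uniformly in $\eps\in(0,1]$.
\end{itemize}
\end{proposition}

\begin{proof}
We apply Corollary \ref{cor-gronwall} with $h^1=J_\eps a(Y)$ and $h^2=J_\eps b(U)$. By the equation,
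\begin{equation}\label{hdot}
\partial_th^1=J_\eps\big[Da(Y)\,\Gamma_t^{-1}\div J_\eps b(U)\big].
\end{equation}
The formula for $\partial_th^2$ is symmetric, so we only discuss $h^1$.

Since $Da$ and $Db$ are bounded,
$$\|h^1\|_{W^{1,q}}\le C(1+\|Y\|_{W^{1,q}}),\qquad\|\partial_th^1\|_{L^q}\le C\|\nabla U\|_{L^q}.$$
Thus \eqref{closure} holds with $s=1$, $\delta=1$ and $\tau=T$, which proves (i).

Next take $R$ larger than the $W^{1,q}$ norm of the data, and let $\tau_R$ be the minimum of $T$ and the first time at which $\|(U,Y)\|_{W^{1,q}}=R$. Up to $\tau_R$ the solution is bounded in $L^\infty$. By \eqref{product}, \eqref{compose} and \eqref{hdot},
$$\|h^1\|_{W^{s,q}}+\|\partial_th^1\|_{W^{s-1,q}}\le C_R\big(1+\|U\|_{W^{s,q}}+\|Y\|_{W^{s,q}}\big),\qquad t\le\tau_R.$$
Corollary \ref{cor-gronwall} and (i) now give, for every $A>0$,
$$\P\Big(\sup_{t\le T}\|(U_t,Y_t)\|_{W^{s,q}}>A\Big)\le\P(\tau_R<T)+C_RA^{-2}\le CR^{-2}+C_RA^{-2}.$$
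Choosing first $R$ and then $A$ large, we obtain (ii).
\end{proof}

\begin{proposition}\label{prop-stability}
Let $(U,Y)$ and $(U',Y')$ solve \eqref{approx} on $[0,\tau]$, $\tau\le T$, with parameters $\eps$ and $\eps'$. Assume that on $[0,\tau]$ their $W^{1,q}$ norms are at most $R$. Unless $\eps=\eps'=0$, assume the same for their $W^{2,q}$ norms. Then
$$\E\sup_{t\le\tau}\|(U_t-U'_t,Y_t-Y'_t)\|_{W^{1,q}}^2\le C_R\big(\|(U_0-U_0',Y_0-Y_0')\|_{W^{1,q}}+\eps+\eps'\big)^2.$$
\end{proposition}

\begin{proof}
We apply Corollary \ref{cor-gronwall} to the differences, with $s=1$, $\delta=\eps+\eps'$ and $h^1=J_\eps a(Y)-J_{\eps'}a(Y')$; again $h^2$ is symmetric. By the $W^{2,q}$ bound, removing the mollifiers changes $h^1$ by at most $C_R\delta$ in $W^{1,q}$. By \eqref{hdot}, it changes $\partial_th^1$ by at most $C_R\delta$ in $L^q$. The remaining expressions are $a(Y)-a(Y')$ and
$$\big(Da(Y)-Da(Y')\big)\,\Gamma_t^{-1}\div b(U)+Da(Y')\,\Gamma_t^{-1}\div\big(b(U)-b(U')\big).$$
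By \eqref{lipschitz} and the embedding $W^{1,q}\subset L^\infty$, their norms in $W^{1,q}$ and $L^q$, respectively, are at most $C_R\|(U-U',Y-Y')\|_{W^{1,q}}$. This verifies \eqref{closure}.
\end{proof}

\subsection{Construction of solutions}\label{subsec-construction}

\begin{proof}[Proof of Theorem \ref{thm-lip}]
We work with the equivalent system \eqref{frame}, on an arbitrary interval $[0,T]$.

\textbf{Step 1: uniqueness and stability.}
Take two solutions with the same data on $[0,\tau]$, and stop them when one of the $W^{1,q}$ norms reaches $R$. They coincide up to this time by Proposition \ref{prop-stability} with $\eps=\eps'=0$. Letting $R\to\infty$ gives uniqueness on $[0,\tau]$.

The estimate \eqref{moment} is Proposition \ref{prop-apriori}(i). For two solutions on $[0,T]$, with data in a fixed bounded subset of $W^{1,q}$ and at distance $\delta$ from each other, the two propositions yield, for large $R$,
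\begin{equation}\label{cauchy}
\P\Big(\sup_{t\le T}\|(U_t-U_t',Y_t-Y_t')\|_{W^{1,q}}>\eta\Big)\le CR^{-2}+C_R\,\delta^2\eta^{-2}.
\end{equation}
This proves continuous dependence on the data.

\textbf{Step 2: smooth data.}
Let $(U^\eps,Y^\eps)$ solve \eqref{approx}. By Proposition \ref{prop-apriori}(ii) with $s=2$, the $W^{2,q}$ norms stay below $R$ on $[0,T]$, outside an event whose probability tends to zero as $R\to\infty$, uniformly in $\eps$. Hence Proposition \ref{prop-stability} shows that $(U^\eps,Y^\eps)$ is Cauchy in probability in $C([0,T],W^{1,q})$ as $\eps\to0$. By interpolation with the bounds of Proposition \ref{prop-apriori}(ii), it is Cauchy in probability in $C([0,T],W^{s,q})$ for every $s$. The limit is adapted and smooth in $x$. Passing to an almost surely convergent subsequence, we see that it solves \eqref{frame}.

\textbf{Step 3: general data.}
Approximate the data in $W^{1,q}$ by smooth ones. By \eqref{cauchy}, the corresponding solutions converge in probability in $C([0,T],W^{1,q})$, and the limit solves \eqref{frame} thanks to \eqref{lipschitz}. By uniqueness, the solutions obtained for different $T$ define a global solution.
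\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-general}]
Choose open sets $\cU_n$ with union $\cU$, such that the closure of $\cU_n$ is a compact subset of $\cU_{n+1}$ and $\cU_1$ contains the range of $U_0$. Choose $\cV_n$ in the same way. Let $a_n,b_n$ be smooth and compactly supported, and equal to $a,b$ on the closures of $\cV_n,\cU_n$. Theorem \ref{thm-lip} provides a global solution $(U^n,V^n)$ for these fluxes. Let $\tau_n>0$ be the first time at which it takes a value outside $\cU_n\times\cV_n$.

Any solution of \eqref{system} solves the $n$-th system until it leaves $\cU_n\times\cV_n$. By Step 1 above, it coincides with $(U^n,V^n)$ until then. In particular, $(U^{n+1},V^{n+1})=(U^n,V^n)$ up to $\tau_n$, and by continuity $\tau_n<\tau_{n+1}$ whenever $\tau_n<\infty$. Define $\tau^*=\lim_n\tau_n$, and $(U,V)=(U^n,V^n)$ up to $\tau_n$.

Property (iii) follows from Theorem \ref{thm-lip}. If $\tau^*<\infty$, then at the time $\tau_n<\tau^*$ the solution takes a value outside $\cU_n\times\cV_n$, for every $n$; this is (ii). Finally, the range of a solution on $[0,\tau]$ is compact, so it lies in $\cU_n\times\cV_n$ for some random $n$. Then $\tau<\tau_n$, and (i) follows.
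\end{proof}

\section{One-dimensional elasticity}\label{sec-1d}

This section is devoted to Theorem \ref{thm-1d}. After the time change of Section \ref{sec-prelim}, we replace $v$ by $v/\nu$ and $\Psi$ by $\Psi/\nu^2$, which preserves \eqref{hyp} up to the value of $C_0$. The system becomes
\begin{equation}\label{1d}
\partial_tF=v_x,\qquad\d v=(\sigma_x+v_{xx})\,\d t+v_x\,\d\beta,\qquad \d[\beta]_t=2\,\d t.
\end{equation}
Here and below $\sigma$ and $\sigma'$ stand for $\sigma(F)$ and $\sigma'(F)$. The means $\bar F$ and $\bar v$ are conserved, and by subtracting a constant we may assume that $\bar v=0$.

Let $(F,v)$ be the smooth solution on $[0,\tau^*)$ given by Theorem \ref{thm-general}. Fix $T>0$. For large $n$, let $\rho=\rho_n$ be the minimum of $T$ and the first time at which $\|(F,v)\|_{C^3}$ reaches $n$. Then $\rho_n<\tau^*$ and $\rho_n\uparrow\tau^*\wedge T$. All computations are made on $[0,\rho]$, where they are justified by boundedness. The constants may depend on $T$, $\Psi$ and the data, but not on $n$ or $x$.

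We use the operator $K=(1-\partial_x^2)^{-1}$. Its kernel is $\cosh(x-\frac12)/(2\sinh\frac12)$ for $x\in[0,1]$, so that
\begin{equation}\label{kernel}
\|Kf\|_{L^\infty}+\|\partial_xKf\|_{L^\infty}\le C\|f\|_{L^1},\qquad Kf\ge C^{-1}\|f\|_{L^1}\ \text{ if }f\ge0.
\end{equation}

\subsection{Integrability of the strain}

We first show that the kinetic energy cannot remain for long near a given point. The functional $I$ in the proof is of the type used in interaction Morawetz estimates \cite{CKSTT}.

\begin{lemma}\label{lem-occupation}
For every $c>0$, we have $\sup_x\E\exp\big(c\int_0^\rho v^2(t,x)\,\d t\big)\le C_c$.
\end{lemma}

\begin{proof}
Let $k=v^2/2$, $\psi=\Psi(F)$ and $e=k+\psi$. It\^o's formula gives the local energy balance
\begin{equation}\label{local-energy}
\d e=\big((\sigma v)_x+k_{xx}\big)\,\d t+k_x\,\d\beta.
\end{equation}
Thus $\|e\|_{L^1}$ is constant. By \eqref{kernel}, the functions $Ke$, $Kk$, $K\psi$ and their first derivatives are bounded by a deterministic constant.

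Consider $I=\<Ke,e\>\in[0,C]$. The second order terms in $\d I$ are
$$2\<Ke,k_{xx}\>+2\<Kk_x,k_x\>=2\<K\psi,k_{xx}\>=2\<K\psi,k\>-2\<\psi,k\>.$$
Consequently,
$$\d I+2\<\psi,k\>\,\d t=\big(2\<K\psi,k\>-2\<\partial_xKe,\sigma v\>\big)\,\d t-2\<\partial_xKe,k\>\,\d\beta.$$
By \eqref{hyp} and the Cauchy--Schwarz inequality,
\begin{equation}\label{flux}
\|\sigma v\|_{L^1}\le C_0\big(\|v\|_{L^1}+\|\psi\|_{L^1}^{1/2}\<\psi,v^2\>^{1/2}\big)\le C\big(1+\<\psi,k\>^{1/2}\big).
\end{equation}
Young's inequality therefore yields
$$\int_0^\rho\<\psi,k\>\,\d t\le C+2\Big|\int_0^\rho\<\partial_xKe,k\>\,\d\beta\Big|.$$
The stochastic integrand is bounded. By \eqref{expmart} and \eqref{flux}, the random variable $\int_0^\rho\|\sigma v\|_{L^1}\,\d t$ has bounded exponential moments of every order.

Now apply $K$ to \eqref{local-energy} and use $Kk_{xx}=Kk-k$. For each $x$,
$$\int_0^\rho k\,\d t=Ke_0-Ke_\rho+\int_0^\rho\big(Kk+\partial_xK(\sigma v)\big)\,\d t+\int_0^\rho\partial_xKk\,\d\beta.$$
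By \eqref{kernel}, \eqref{expmart} and the previous paragraph, every term on the right-hand side has exponential moments of every order, uniformly in $x$. H\"older's inequality completes the proof.
\end{proof}

The next proof adapts the change of unknown used by Andrews \cite{And} and Pego \cite{Pego} in viscoelasticity.

\begin{lemma}\label{lem-strain}
We have $\E\sup_{t\le\rho}\big(\|\sigma\|_{L^4}^4+\|\sigma'\|_{L^4}^4\big)\le C$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the primitive of $v$ with zero mean. Energy conservation and \eqref{hyp} give $|\varphi|+|\bar\sigma|\le C$. Integrating \eqref{1d} in space, we obtain
$$\d\varphi=(\sigma-\bar\sigma+v_x)\,\d t+v\,\d\beta.$$
Fix $x$, and define
$$\zeta_t=\varphi(t,x)-\int_0^tv(t',x)\,\d\beta_{t'},\qquad y_t=F(t,x)-\zeta_t,\qquad Z=\sup_{t\le\rho}|\zeta_t|.$$
By Lemma \ref{lem-occupation} and \eqref{expmart}, $\E e^{cZ}\le C_c$ for every $c>0$. The process $y$ is of class $C^1$, with $\dot y=\bar\sigma-\sigma(F)$.

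Whenever $|y|>Z$, the number $F=y+\zeta$ has the sign of $y$, and $|F|\le2|y|$. Since $\sigma'\ge-C_0$, we have $\sigma(F)\,{\rm sgn}\,F\ge-|\sigma(0)|-C_0|F|$. Hence $\frac{\d}{\d t}|y|\le C(1+|y|)$ at such times, and Gronwall's inequality gives
$$\sup_{t\le\rho}|F(t,x)|\le C(1+Z).$$
By \eqref{hyp}, $\sigma$ and $\sigma'$ grow at most exponentially. It follows that $\E\sup_{t\le\rho}(\sigma^4+\sigma'^4)(t,x)\le C$, and we integrate over $x$.
\end{proof}

\subsection{Gradient estimates}

Corollary \ref{cor-gronwall} would require $\sigma'$ to be bounded, whereas Lemma \ref{lem-strain} only controls it in $L^4$. We make up for this by estimating $F_x$ in $L^4$ and $v_x$ in $L^2$. The gain of integrability comes once more from the Brownian motion of the velocity.

For $R$ larger than the initial value of $\|\sigma\|_{L^4}+\|\sigma'\|_{L^4}$, let $\tau$ be the minimum of $\rho$ and the first time at which this quantity reaches $R$.

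\begin{lemma}\label{lem-gradient}
We have $\E\sup_{t\le\tau}\big(\|v_x\|_{L^2}^4+\|F_x\|_{L^4}^4\big)\le C_R$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $R$. Introduce
$$w=v_x-\sigma,\qquad \eta=F_x-v,\qquad Q=1+\|w\|_{L^2}^2+\|\eta\|_{L^4}^2.$$
Since $\bar v=0$, on $[0,\tau]$ we have
\begin{equation}\label{Q}
\|v\|_{L^\infty}^2\le\|v_x\|_{L^2}^2\le CQ,\qquad\|F_x\|_{L^4}^2\le CQ,\qquad\|\sigma_x\|_{L^2}^2\le R^2\|F_x\|_{L^4}^2\le CQ.
\end{equation}
It is thus enough to bound $\E\sup_{t\le\tau}Q_t^2$.

\textbf{Step 1: estimate of $w$.}
From \eqref{1d} and $\partial_t\sigma=\sigma'v_x$, we get
$$\d w=(w_{xx}+2\sigma_{xx}-\sigma'v_x)\,\d t+(w_x+\sigma_x)\,\d\beta.$$
By It\^o's formula, $\kappa=w^2/2$ satisfies
$$\d\kappa=\big(\kappa_{xx}+2(w\sigma_x)_x+\sigma_x^2-\sigma'v_xw\big)\,\d t+(\kappa_x+w\sigma_x)\,\d\beta.$$
The last drift term is bounded from above:
$$-\sigma'v_xw=-\sigma'w^2-\sigma\sigma'w\le(C_0+1)w^2+\sigma^2\sigma'^2,\qquad\|\sigma^2\sigma'^2\|_{L^1}\le R^4.$$
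We apply $K$, which preserves inequalities, and put $\Theta_t(x)=\int_0^t\kappa(t',x)\,\d t'$. Using $K\kappa_{xx}=K\kappa-\kappa$, \eqref{kernel} and \eqref{Q}, we find for each $x$ and $t\le\tau$ that
$$K\kappa_t(x)+\Theta_t(x)\le C+C\int_0^tQ\,\d t'+\int_0^t\big(\partial_xK\kappa+K(w\sigma_x)\big)(x)\,\d\beta.$$
The stochastic integrand is bounded by $CQ$, and $K\kappa\ge C^{-1}\|w\|_{L^2}^2$ by \eqref{kernel}. Squaring and using the BDG inequality, we arrive at
\begin{equation}\label{w-bound}
\E\sup_{t'\le t\wedge\tau}\|w_{t'}\|_{L^2}^4+\sup_x\E\,\Theta_{t\wedge\tau}(x)^2\le C+C\,\E\int_0^{t\wedge\tau}Q^2\,\d t'.
\end{equation}

\textbf{Step 2: estimate of $\eta$.}
By \eqref{1d}, for each $x$ we have $\d\eta=-\sigma'(\eta+v)\,\d t-v_x\,\d\beta$. Hence
$$\d\eta^4=\big(-4\sigma'\eta^3(\eta+v)+12\eta^2v_x^2\big)\,\d t-4\eta^3v_x\,\d\beta.$$
Since $\sigma'+C_0\ge0$ and $-4\eta^3(\eta+v)\le v^4$, we have
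$$-4\sigma'\eta^3(\eta+v)\le(\sigma'+C_0)v^4+C(\eta^4+v^4).$$
Write $\eta^*=\sup_{t'\le t\wedge\tau}|\eta(t',x)|$ and $S=\int_0^{t\wedge\tau}v_x^2(t',x)\,\d t'$. The BDG inequality gives
$$\E(\eta^*)^4\le\eta_0^4+C\,\E\int_0^{t\wedge\tau}\big(\eta^4+(1+|\sigma'|)v^4\big)\,\d t'+C\,\E\big[(\eta^*)^2S+(\eta^*)^3S^{1/2}\big].$$
By Young's inequality, the last term is at most $\frac12\E(\eta^*)^4+C\,\E S^2$. Moreover, $v_x=w+\sigma$ implies
$$S^2\le C\,\Theta_{t\wedge\tau}^2+C\int_0^{t\wedge\tau}\sigma^4\,\d t'.$$
We now integrate over $x$. By \eqref{Q}, $\int(1+|\sigma'|)v^4\,\d x\le(1+R)\|v\|_{L^\infty}^4\le CQ^2$. Together with \eqref{w-bound}, this yields
\begin{equation}\label{eta-bound}
\E\sup_{t'\le t\wedge\tau}\|\eta_{t'}\|_{L^4}^4\le C+C\,\E\int_0^{t\wedge\tau}Q^2\,\d t'.
\end{equation}
Adding \eqref{w-bound} and \eqref{eta-bound}, we conclude by Gronwall's inequality.
\end{proof}

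\begin{proof}[Proof of Theorem \ref{thm-1d}]
Lemma \ref{lem-strain} shows that $\P(\tau<\rho_n)\le CR^{-4}$. Since $\bar v=0$ and $\bar F$ is conserved,
$$\|(F,v)\|_{L^\infty}\le C\big(1+\|F_x\|_{L^4}+\|v_x\|_{L^2}\big).$$
Lemma \ref{lem-gradient} then gives, for every $A>0$,
$$\P\Big(\sup_{t\le\rho_n}\|(F_t,v_t)\|_{L^\infty}>A\Big)\le CR^{-4}+C_RA^{-4},$$
with constants independent of $n$. Letting successively $n$, $A$ and $R$ tend to infinity, we deduce that $(F,v)$ is almost surely bounded on $[0,\tau^*\wedge T)\times\T$. By Theorem \ref{thm-general}(ii), $\tau^*>T$ almost surely. As $T$ is arbitrary, the solution is global. Uniqueness and smoothness follow from parts (i) and (iii) of the same theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agr} A. Agresti, On the absence of blow-up in the 3D Navier--Stokes equations with transport noise. arXiv:2607.15140.

\bibitem{ABT} D. Alonso-Or\'an, A. Bethencourt de Le\'on, S. Takao, The Burgers' equation with stochastic transport: shock formation, local and global existence of smooth solutions. \emph{NoDEA Nonlinear Differential Equations Appl.} 26 (2019).

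\bibitem{And} G. Andrews, On the existence of solutions to the equation $u_{tt}=u_{xxt}+\sigma(u_x)_x$. \emph{J. Differential Equations} 35 (1980), 200--231.

\bibitem{BMX} M. Bagnara, M. Maurelli, F. Xu, No blow-up by nonlinear It\^o noise for the Euler equations. \emph{Electron. J. Probab.} 30 (2025).

\bibitem{BBO} G. Basile, C. Bernardin, S. Olla, Momentum conserving model with anomalous thermal conductivity in low dimensional systems. \emph{Phys. Rev. Lett.} 96 (2006), 204303.

\bibitem{BM} D. Breit, P. R. Mensah, Strong transport noise prevents self-intersection in 2D fluid-structure interaction. arXiv:2610.09811.

\bibitem{CG} R. Catellier, M. Gubinelli, Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.} 126 (2016), 2323--2366.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} 57 (2004), 987--1014.

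\bibitem{Daf} C. M. Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed. Springer, 2016.

\bibitem{DR} R. Duboscq, A. R\'eveillac, Stochastic regularization effects of semi-martingales on random functions. \emph{J. Math. Pures Appl.} 106 (2016), 1141--1173.

\bibitem{Fla} F. Flandoli, \emph{Random Perturbation of PDEs and Fluid Dynamic Models}. Lecture Notes in Math. 2015, Springer, 2011.

\bibitem{FGL} F. Flandoli, L. Galeati, D. Luo, Delayed blow-up by transport noise. \emph{Comm. Partial Differential Equations} 46 (2021), 1757--1788.

\bibitem{FGP} F. Flandoli, M. Gubinelli, E. Priola, Well-posedness of the transport equation by stochastic perturbation. \emph{Invent. Math.} 180 (2010), 1--53.

\bibitem{FL} F. Flandoli, D. Luo, High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Related Fields} 180 (2021), 309--363.

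\bibitem{Gal} L. Galeati, On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8 (2020), 833--868.

\bibitem{GG} P. Gassiat, B. Gess, Regularization by noise for stochastic Hamilton--Jacobi equations. \emph{Probab. Theory Related Fields} 173 (2019), 1063--1098.

\bibitem{GS} B. Gess, P. E. Souganidis, Long-time behavior, invariant measures, and regularizing effects for stochastic scalar conservation laws. \emph{Comm. Pure Appl. Math.} 70 (2017), 1562--1597.

\bibitem{John} F. John, Formation of singularities in one-dimensional nonlinear wave propagation. \emph{Comm. Pure Appl. Math.} 27 (1974), 377--405.

\bibitem{Lax} P. D. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations. \emph{J. Math. Phys.} 5 (1964), 611--613.

\bibitem{LL} C. Liu, D. Luo, arXiv preprint on scaling limits of nonlinear wave equations with transport noise (cited from memory; not used in the proofs).

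\bibitem{Met} G. M\'etivier, Remarks on the well-posedness of the nonlinear Cauchy problem. \emph{Contemp. Math.} 368 (2005), 337--356.

\bibitem{NVW} J. van Neerven, M. Veraar, L. Weis, Stochastic integration in UMD Banach spaces. \emph{Ann. Probab.} 35 (2007), 1438--1478.

\bibitem{Pego} R. L. Pego, Phase transitions in one-dimensional nonlinear viscoelasticity: admissibility and stability. \emph{Arch. Rational Mech. Anal.} 97 (1987), 353--394.

\bibitem{Ryb} P. Rybka, Dynamical modelling of phase transitions by means of viscoelasticity in many dimensions. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 121 (1992), 101--138.

\bibitem{Tay} M. E. Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, 2nd ed. Springer, 2011.

\end{thebibliography}

\end{document}
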